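\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Every Gaussian maximum has a Gumbel factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The centered maxima of branching Brownian motion, of the planar Gaussian free field and of other log-correlated fields converge to a Gumbel variable plus an independent random shift. We show that this form of the limit does not come from the correlation structure. For every centered Gaussian vector in $\RR^n$, whatever its covariance, the positive part of the maximum is within total variation distance $C(\log n)^{-1/6}$ of $W\exp\{G/(2\log n)\}$, where $G$ is standard Gumbel and $W$ is independent of $G$.

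In particular, whenever the union bound gives the leading order of the maximum, randomly shifted Gumbel laws are the only possible limits on the Gumbel scale. For all such fields, low temperature partition functions have a stable factor, and freezing with the critical tail exponent implies that the extremal process is a randomly shifted decorated Poisson process. We also obtain the sharp lower bound on the variance of a Gaussian maximum, and exact identities for free fields and cover times on arbitrary finite graphs.
\end{abstract}
\maketitle

\section{Introduction}

Let $Z_1,\ldots,Z_n$ be independent standard Gaussian variables. Their maximum is close to $\sqrt{2\log n}$, and there are constants $c_n\sim\sqrt{2\log n}$ such that
\begin{equation}\label{eq:iid}
\sqrt{2\log n}\,\Big(\max_{i\le n}Z_i-c_n\Big)\overset{d}{\longrightarrow}G.
\end{equation}
Here and throughout, $G$ has the standard Gumbel distribution, $\PP\{G\le y\}=\exp\{-e^{-y}\}$. The limit survives weak dependence \cite{Berman}.

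Under strong dependence the limit changes, and it has been computed one class of models at a time. For the maximum $M_t$ of branching Brownian motion (BBM), the results of Bramson \cite{Bramson} and of Lalley and Sellke \cite{LS} give
\[
\PP\{M_t-m_t\le y\}\longrightarrow\EE\exp\{-CZe^{-\sqrt2y}\},
\]
where $m_t$ is deterministic and $Z$ is the limit of the derivative martingale. Limits of the same form were later found for branching random walks \cite{Aidekon}, for the planar Gaussian free field \cite{BDZ}, and for large classes of log-correlated fields \cite{Madaule,DRZ,SchZ}. They also occur for some stationary sequences with slowly decaying correlations \cite{MY}.

\begin{defn}
A probability measure on $\RR$ is a \emph{randomly shifted Gumbel law of rate $c>0$} if it is the law of $S+G/c$, with $S$ independent of $G$.
\end{defn}

In each of these works the Gumbel variable is traced to a structural feature of the model, such as branching, a Markov property or decay of correlations. We show that for Gaussian fields no such feature is needed. The consequence is easiest to state for the following class, introduced by Chatterjee \cite{Chatterjee}.

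\begin{defn}\label{def:extremal}
For $n$ in an unbounded set of integers, let $X^{(n)}$ be a centered Gaussian vector in $\RR^n$. Put
\[
M_n=\max_iX^{(n)}_i,\qquad\sigma_n^2=\max_i\Var X^{(n)}_i>0,\qquad m_n=\sigma_n\sqrt{2\log n}.
\]
The sequence is \emph{extremal} if $\EE M_n/m_n\to1$.
\end{defn}

The inequality $\EE M_n\le m_n$ always holds, by the union bound, so extremality says only that this bound is sharp to first order. By Gaussian concentration it implies $M_n/m_n\to1$ in probability. We write $\dtv$ for the total variation distance between the laws of two random variables. The following is a special case of our main result, Theorem \ref{thm:main}.

\begin{cor}\label{cor:intro}
For every extremal sequence there are random variables $S_n$, independent of $G$, such that
\[
\dtv\Big(\frac{\sqrt{2\log n}}{\sigma_n}\,M_n,\ S_n+G\Big)\longrightarrow0.
\]
In particular, every subsequential limit in distribution of $\sigma_n^{-1}\sqrt{2\log n}\,(M_n-b_n)$, for any constants $b_n$, is a randomly shifted Gumbel law of rate $1$.
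\end{cor}

This is an extremal types theorem with no assumption on the dependence beyond the leading order of the maximum. Theorem \ref{thm:main} removes that assumption too.

Our starting point is the work of Subag and Zeitouni \cite{SZ} on freezing. Derrida and Spohn \cite{DS} observed that for BBM the function
\begin{equation}\label{eq:DS}
y\mapsto\EE\exp\Big\{-\sum_ie^{\beta(X_i-y)}\Big\}
\end{equation}
has a limiting shape, and that this shape stops changing once $\beta$ exceeds a critical value $\beta_c$. Subag and Zeitouni studied point processes whose Laplace functional has a single shape $g$ under translation of the test function. Under a tail condition, they proved that such a process is a randomly shifted decorated Poisson point process, provided that $g$ is a randomly shifted Gumbel distribution function. They conjectured that this proviso is superfluous. They also suggested that the different limit laws found by physicists for log-correlated fields \cite{CLD,FB} differ only through the random shift. Corollary \ref{cor:intro} confirms that suggestion for all extremal Gaussian fields. It also removes the proviso for limits of such fields, when the tail exponent is $\beta_c$.

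We do not prove tightness or convergence, and we do not identify the shift. These depend on the model, and the first two can fail. The point is that the form of the limit does not depend on the model.

Section \ref{sec:main} states the results, and Section \ref{sec:relations} compares them with earlier work. Section \ref{sec:peeling} introduces a decomposition of a Gaussian vector along faces of an orthant, which is used in Section \ref{sec:proof} to prove the main theorem. In Section \ref{sec:freezing} we derive the corollaries and give three examples. Two appendices contain the exact identities and some facts on exponential variables.

\section{Main Results}\label{sec:main}

We write $x^+=\max(x,0)$.

\begin{thm}\label{thm:main}
There is a universal constant $C$ with the following property. Let $n\ge2$, let $X$ be a centered Gaussian vector in $\RR^n$ with an arbitrary covariance matrix, and let $M=\max_iX_i$. Then there is a random variable $W\ge0$, independent of $G$, such that
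\begin{equation}\label{eq:main}
\dtv\Big(M^+,\ W\exp\Big\{\frac{G}{2\log n}\Big\}\Big)\le C(\log n)^{-1/6}.
\end{equation}
The same holds if $X$ is a mixture of centered Gaussian vectors, that is, if its covariance matrix is random.
\end{thm}

The variances need not be comparable, and the covariance may be singular. For independent coordinates, \eqref{eq:iid} shows that the scale $1/(2\log n)$ cannot be multiplied by a constant larger than $1$. We do not claim that the exponent $1/6$ is optimal.

\begin{rem}
In geometric terms, $M^+$ is the gauge, evaluated at a standard Gaussian point, of a polyhedron that has at most $n$ facets and contains the origin in its interior. Applied to $(X,-X)$, the theorem also covers $\max_i|X_i|$.
\end{rem}

When the maximum is concentrated, the factorization becomes additive. Corollary \ref{cor:intro} follows from the case $b_n=m_n$ of the next statement.

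\begin{cor}\label{cor:additive}
Let $X^{(n)}\in\RR^n$ be mixtures of centered Gaussian vectors, with maxima $M_n$. Let $b_n>0$ and put $Y_n=\frac{2\log n}{b_n}(M_n-b_n)$. If $M_n/b_n\to1$ in probability, then
\[
\dtv(Y_n,\,S_n+G)\longrightarrow0
\]
for some $S_n$ independent of $G$. If $Y_n$ converges in distribution, the limit is a randomly shifted Gumbel law of rate $1$.
\end{cor}

It follows that independent coordinates give, asymptotically, the most concentrated Gaussian maximum on the relative scale.

\begin{cor}\label{cor:variance}
As $n\to\infty$, uniformly over centered Gaussian vectors in $\RR^n$ and over $a,t>0$,
\[
\PP\big\{t<M\le te^{a/(2\log n)}\big\}\le\frac ae+o(1),\qquad
\Var M\ge\Big(\frac{\pi^2}{6}-o(1)\Big)\Big(\frac{\EE M}{2\log n}\Big)^2.
\]
The constants $1/e$ and $\pi^2/6$ are optimal.
\end{cor}

We turn to freezing. For a point process $\xi$ on $\RR$, let $\mathcal M(\xi)$ be its rightmost point and put
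\[
L_\xi[f\,|\,y]=\EE\exp\Big\{-\int f(x-y)\,\xi(dx)\Big\}.
\]
Following \cite{SZ}, we consider two properties, each depending on a constant $c>0$.
\begin{itemize}
\item[(US)$_c$] There is an increasing function $g$ with $\lim_{x\to\infty}\frac{1-g(x+y)}{1-g(x)}=e^{-cy}$ for all $y$, such that $L_\xi[f\,|\,\cdot\,]$ is a translate of $g$ for every nonzero, nonnegative, continuous $f$ of compact support.
\item[(SDP)$_c$] $\xi$ has the law of $\sum_{i}\sum_{d\in D_i}\delta_{S+\zeta_i+d}$. Here $(\zeta_i)$ is a Poisson process of intensity $e^{-cx}dx$, the $D_i$ are i.i.d.\ point processes, $S$ is a real random variable, and all of these are independent.
\end{itemize}
For $0<\alpha<1$, let $\mathcal S_\alpha$ be a positive stable variable, with $\EE e^{-s\mathcal S_\alpha}=e^{-s^\alpha}$.

\begin{cor}\label{cor:freezing}
Let $X^{(n)}$ be extremal and normalized so that $\sqrt{2\log n}/\sigma_n\to\beta_c\in(0,\infty)$. Let $b_n$ be any constants.
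\begin{enumerate}
\item[(a)] Let $\beta>\beta_c$, and suppose that $\sum_ie^{\beta(X_i^{(n)}-b_n)}$ converges in distribution to a variable $\mathcal Z$ with values in $(0,\infty)$. Then $y\mapsto\EE\exp\{-e^{-\beta y}\mathcal Z\}$ is the distribution function of a randomly shifted Gumbel law of rate $\beta_c$. Equivalently,
\[
\mathcal Z\overset d=V\,\mathcal S_{\beta_c/\beta},
\]
with $V>0$ independent of $\mathcal S_{\beta_c/\beta}$.
\item[(b)] Suppose that $\sum_i\delta_{X_i^{(n)}-b_n}$ converges in distribution, for the vague topology on $(-\infty,\infty]$, to an almost surely nonzero point process $\xi$ on $\RR$. If $\xi$ satisfies {\rm(US)}$_{\beta_c}$, then it satisfies {\rm(SDP)}$_{\beta_c}$.
\end{enumerate}
\end{cor}

Part (a) says that one feature of freezing is universal. For every $\beta>\beta_c$, the limit of \eqref{eq:DS} has a Gumbel factor whose rate is $\beta_c$ rather than $\beta$. The remaining shift may still depend on $\beta$; see Example \ref{ex:product}.

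Finally, there are two settings in which a related factorization holds with no error term. The second is not Gaussian.

\begin{thm}\label{thm:exact}
\begin{enumerate}
\item[(a)] Let $\eta$ be the Gaussian free field on a finite connected network, pinned to $0$ at a vertex $\partial$. Let $U$ be a nonempty set of vertices other than $\partial$, and let $\sigma^2=\min_{v\in U}\Var\eta_v$. There is a random integer $N\ge0$, independent of i.i.d.\ standard Gaussian variables $Z_i$, such that
\[
\Big(\max_{v\in U}\eta_v\Big)^+\overset d=\sigma\max_{i\le N}|Z_i|,
\]
where an empty maximum is $0$.
\item[(b)] Let points fall in a space $\Omega$ according to a Poisson process of intensity $\mu(d\omega)\,dt$. Let $A_1,\ldots,A_n\subset\Omega$ satisfy $0<\mu(A_i)\le1$, and let $T$ be the first time at which every $A_i$ contains a point. There is a random integer $N\ge1$, independent of i.i.d.\ standard exponential variables $E_i$, such that
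\[
T\overset d=\max_{i\le N}E_i.
\]
\end{enumerate}
\end{thm}

In (b), since $\max_{i\le k}E_i-\log k\to G$, every limit in distribution of $T-t$ along a sequence of covering problems with $t\to\infty$ is a randomly shifted Gumbel law of rate $1$. This applies to any finite irreducible continuous-time Markov chain, when time is measured by a suitable multiple of the local time at a fixed state. One takes for $\Omega$ the space of excursions from that state, and for $A_v$ the set of excursions that visit $v$. Then $T$ is the cover time.

\section{Relations to other works}\label{sec:relations}

\subsection{Log-correlated and stationary fields}

The proofs in \cite{BDZ,Madaule,DRZ,SchZ} split the field into a coarse part and many nearly independent fine parts, and compute the right tail of the maximum of each fine part. The Gumbel variable comes from the independence, and the shift comes from the coarse part. Biskup and Louidor \cite{BL} found a softer route. They first use the fact that near-maxima of the planar free field are either very close or very far apart. They then show that the limiting process of local maxima is invariant under independent Brownian motions, which forces it to be a Cox process.

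These arguments give much more than ours for the models they treat, but they need the geometry of near-maxima. We need none of it, and our result holds when near-maxima have intermediate correlations (Example \ref{ex:product}).

For a concrete comparison, consider the fields on a box of side $N$ in $\mathbb Z^d$ studied by Ding, Roy and Zeitouni \cite{DRZ}. Their assumptions (A.0) and (A.1) control the covariance up to bounded errors and imply that the centered maximum is tight. They give examples in which it does not converge, and they obtain a randomly shifted Gumbel limit under two further assumptions. By Corollary \ref{cor:intro}, under (A.0) and (A.1) alone every subsequential limit is a randomly shifted Gumbel law of rate $\sqrt{2d}$.

Stationary Gaussian sequences whose correlations $\rho(j)$ tend to $0$ are extremal \cite{Pickands}. The limit is Gumbel if $\rho(j)\log j\to0$ \cite{Berman}. It is the sum of a Gumbel and a Gaussian variable if $\rho(j)\log j$ has a positive finite limit \cite{MY}. For slower, sufficiently regular decay it is Gaussian on a larger scale \cite{MY,LM}. Corollary \ref{cor:intro} requires neither a rate of decay nor regularity.

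For cover times, randomly shifted Gumbel limits were obtained on the binary tree in \cite{CLS,DRoZ}. We have not found Theorem \ref{thm:main} or Theorem \ref{thm:exact} in the literature.

\subsection{Anti-concentration and the origin of the method}

The closest general results are anti-concentration bounds. Ylvisaker \cite{Ylvisaker} showed that, for unit variances, the density of the maximum is the Gaussian density times a nondecreasing function. Related bounds include Nazarov's estimate on the Gaussian surface area of polytopes (see \cite{KOS}), the inequalities of Chernozhukov, Chetverikov and Kato \cite{CCK}, and the lower bounds on the variance in \cite{DEZ,Giessing}. These bound the size of the fluctuations from below, up to constants. Corollary \ref{cor:variance} has the sharp constants, and Theorem \ref{thm:main} also constrains the shape of the law.

Ylvisaker's monotonicity essentially exhibits one exponential variable inside the maximum. By R\'enyi's representation \cite{Renyi}, a Gumbel variable is, after centering, a sum of independent exponential variables of rates $1,2,3,\ldots$. Our proof finds these one after another. It follows a piecewise linear path that lowers the largest coordinates while keeping them tied. Paths of this kind appear in least angle regression, where for orthogonal designs the rescaled gaps between knots are asymptotically exponential with rates $1,2,3,\ldots$ \cite{LTTT}.

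The main point here is the choice of direction. We move along the point of minimal Cameron--Martin norm on the current face. With this choice the path never leaves a face it has entered, and a union bound over faces shows that the $l$-th rate is at most about $l$, whatever the covariance.

\section{Peeling the maximum}\label{sec:peeling}

In this section $X$ is a centered Gaussian vector with an invertible covariance matrix $\Sigma$. We fix an integer $k\ge2$ and put
\[
\lambda=2\log n,\qquad\delta=1/k.
\]
We equip $\RR^n$ with the inner product $\langle x,y\rangle=x^{T}\Sigma^{-1}y$ and its norm $|\cdot|$. Thus $X$ has density proportional to $e^{-|x|^2/2}$, and for deterministic $h$ the variable $\langle X,h\rangle$ is centered Gaussian with variance $|h|^2$.

Write $x(j)$ for the $j$-th coordinate of $x$, and $r(x)=\max_jx(j)$. For a nonempty set $J\subset\{1,\ldots,n\}$, define
\begin{align*}
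F_J&=\{x:\ x(j)=1\text{ for }j\in J,\ \ x(j)\le1\text{ for }j\notin J\},\\
C_J&=\{x:\ r(x)>0,\text{ and }x(j)=r(x)\text{ if and only if }j\in J\}.
\end{align*}
Let $h_J$ be the point of minimal norm in the closed convex set $F_J$; it is nonzero. Let $\vol_J$ be Lebesgue measure on $C_J$ in the coordinates $r(x)$ and $(x(j))_{j\notin J}$. When $J$ is a singleton, this is Lebesgue measure on $\RR^n$ restricted to $C_J$.

\begin{lem}\label{lem:faces}
If $J\subset J'$, then $\langle h_J,h_{J'}\rangle\ge0$, and $\langle x,h_J\rangle\ge r(x)|h_J|^2$ for every $x\in C_{J'}$.
\end{lem}

\begin{proof}
By minimality, $\langle y,h_J\rangle\ge|h_J|^2$ for all $y\in F_J$. Both $h_{J'}$ and $x/r(x)$ lie in $F_{J'}$, which is contained in $F_J$.
\end{proof}

\begin{defn}
A \emph{step} from $x\in C_J$ is the following random operation. Follow the path
\[
t\mapsto x-r(x)\big(1-e^{-t/\lambda}\big)h_J,\qquad t\ge0,
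\]
whose coordinates in $J$ all equal $r(x)e^{-t/\lambda}$. Stop when the path leaves $C_J$, or when an independent exponential clock of rate $\delta$ rings, whichever happens first. Let $\tau$ be the stopping time and $x'$ the stopping point.
\end{defn}

The path can leave $C_J$ only because another coordinate ties with those in $J$. Hence $x'\in C_{J'}$ for some $J'\supset J$, and
\begin{equation}\label{eq:back}
r(x)=r(x')e^{\tau/\lambda},\qquad x=x'+r(x')\big(e^{\tau/\lambda}-1\big)h_J.
\end{equation}
The clock keeps every step short. This will allow us to treat concentrated and widely spread maxima together.

\begin{lem}\label{lem:step}
If $x$ is distributed according to the measure $\vol_J$, then $(x',\tau)$ is distributed according to the measure
\[
\sum_{J'}c_{J,J'}\;r(x')^{|J'|-|J|}\,e^{\tau/\lambda-\delta\tau}\,\vol_{J'}(dx')\,\mathbf 1_{\{\tau>0\}}d\tau .
\]
The sum runs over $J'=J$ and $J'=J\cup\{j\}$ with $j\notin J$, and the constants are $c_{J,J}=\delta$ and $c_{J,J\cup\{j\}}=(1-h_J(j))/\lambda$.
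\end{lem}

\begin{proof}
Along the ray $\Delta\mapsto x-\Delta h_J$, the difference between a coordinate in $J$ and the coordinate $j\notin J$ decreases at the constant rate $1-h_J(j)\ge0$. The points $x$ for which two of these differences vanish simultaneously lie in finitely many hyperplanes, and may be ignored.

Consider first the case in which $j$ joins $J$. This requires $h_J(j)<1$. The map $(x',\Delta)\mapsto x'+\Delta h_J$ is a linear bijection from $C_{J\cup\{j\}}\times(0,\infty)$ onto the set of $x\in C_J$ whose path leaves $C_J$ through $C_{J\cup\{j\}}$. In coordinates it reads
\[
r(x)=r(x')+\Delta,\qquad x(j)=r(x')+\Delta h_J(j),\qquad x(i)=x'(i)+\Delta h_J(i)
\]
for $i\notin J\cup\{j\}$. Its Jacobian is therefore $1-h_J(j)$. By \eqref{eq:back} we have $d\Delta=\lambda^{-1}r(x')e^{\tau/\lambda}d\tau$, and the clock has not rung by time $\tau$ with probability $e^{-\delta\tau}$. This gives the term $J'=J\cup\{j\}$.

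Now consider the case in which the clock rings first, at time $\tau$. For fixed $\tau$, the map $x'\mapsto x$ in \eqref{eq:back} is a linear bijection from $C_J$ onto the set of points whose path is still in $C_J$ at time $\tau$. In coordinates it is triangular, with Jacobian $e^{\tau/\lambda}$. The clock has density $\delta e^{-\delta\tau}$. This gives the term $J'=J$.
\end{proof}

On the event $\{M>0\}$, the point $x_1=X$ almost surely lies in $C_{J_1}$ for a singleton $J_1$. Perform $k$ successive steps with independent clocks. This produces points $x_l\in C_{J_l}$ for $l\le k+1$, and times $\tau_1,\ldots,\tau_k$. By Lemma \ref{lem:step}, almost surely $J_1\subset\cdots\subset J_{k+1}$ and $|J_l|\le l$. Put
\[
z=x_{k+1},\qquad r=r(z),\qquad h_l=h_{J_l},\qquad\mathcal H=\sigma(J_1,\ldots,J_{k+1},z).
\]
By \eqref{eq:back}, the levels $r_l=r(x_l)$ satisfy $r_l=r\exp\{(\tau_l+\cdots+\tau_k)/\lambda\}$. With $\Delta_l=r_l-r_{l+1}$, we obtain
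\begin{equation}\label{eq:decomp}
X=z+\sum_{l=1}^k\Delta_lh_l,\qquad\lambda\log M=\lambda\log r+\sum_{l=1}^k\tau_l.
\end{equation}
For independent coordinates of equal variance, $h_J$ is the indicator of $J$. If in addition no clock rings, the $\Delta_l$ are the gaps between the top order statistics.

\begin{prop}\label{prop:density}
On $\{M>0\}$, the conditional density of $(\tau_1,\ldots,\tau_k)$ given $\mathcal H$ is proportional, on $(0,\infty)^k$, to
\begin{equation}\label{eq:density}
\exp\Big\{-\delta\sum_l\tau_l+\frac1\lambda\sum_l|J_l|\tau_l-\sum_l\Delta_l\langle z,h_l\rangle-\frac12\Big|\sum_l\Delta_lh_l\Big|^2\Big\}.
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:step} $k$ times, starting from the density $e^{-|x_1|^2/2}$. At each stage $x_l$ is a function of $(J_l,x_{l+1},\tau_l)$, so the factors already obtained are carried along unchanged. With respect to counting measure on chains of sets times $\vol_{J_{k+1}}(dz)\,d\tau$, the joint density is thus proportional to
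\[
\exp\Big\{-\frac12\Big|z+\sum_l\Delta_lh_l\Big|^2\Big\}\prod_{l=1}^kc_{J_l,J_{l+1}}\,r_{l+1}^{|J_{l+1}|-|J_l|}\,e^{\tau_l/\lambda-\delta\tau_l}.
\]
In the product, the total exponent of $e^{\tau_i/\lambda}$ is $1+\sum_{l<i}(|J_{l+1}|-|J_l|)=|J_i|$. Expanding the square and dropping the $\mathcal H$-measurable factors gives \eqref{eq:density}.
\end{proof}

To first order $\Delta_l\approx r\tau_l/\lambda$, so the relevant rates are the $\mathcal H$-measurable variables
\[
a_l=\frac{r\langle z,h_l\rangle}{\lambda},\qquad 1\le l\le k.
\]
The next lemma is the only place where the number of coordinates enters.

\begin{lem}\label{lem:rates}
On $\{M>0\}$ we have $a_l\ge r^2|h_l|^2/\lambda\ge0$ for all $l\le k$. Moreover,
\[
\PP\{M>0,\ a_l>(1+\delta)l\text{ for some }l\le k\}\le2k/\lambda.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:faces} and \eqref{eq:decomp},
\begin{equation}\label{eq:chain}
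r|h_l|^2\le\langle z,h_l\rangle\le\langle X,h_l\rangle.
\end{equation}
The first inequality proves the first claim.

Put $u_l=\sqrt{(1+\delta)l\lambda}$. There are at most $n^l$ nonempty sets $J$ with $|J|\le l$. For each of them,
\[
\PP\{\langle X,h_J\rangle>u_l|h_J|\}\le e^{-u_l^2/2}=n^{-(1+\delta)l}.
\]
Hence, outside an event of probability at most
\[
\sum_{l\ge1}n^{-\delta l}=\frac1{e^{\delta\lambda/2}-1}\le\frac{2k}\lambda,
\]
we have $\langle X,h_l\rangle\le u_l|h_l|$ for all $l\le k$. In that case \eqref{eq:chain} gives first $r|h_l|\le u_l$, and then $r\langle z,h_l\rangle\le r\,u_l|h_l|\le u_l^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We take $k=\lfloor\lambda^{1/6}\rfloor$. By enlarging $C$ we may assume that $k\ge2$. It suffices to bound the left side of \eqref{eq:main} by $O(1/k)$. All implicit constants in this section are universal.

\subsection{Invertible covariance}

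Let $\mathcal G$ be the event that $M>0$ and $a_l\le(1+\delta)l$ for all $l\le k$. It is $\mathcal H$-measurable, and by Lemma \ref{lem:rates},
\begin{equation}\label{eq:bad}
\PP\{M>0,\ \mathcal G^c\}=O(1/k).
\end{equation}
On $\mathcal G$, let $P$ be the conditional law of $(\tau_1,\ldots,\tau_k)$ given $\mathcal H$. Let $Q$ be the law of $k$ independent exponential variables with rates $a_l+\delta$.

\begin{lem}\label{lem:tv}
We have $\EE[\dtv(P,Q);\,\mathcal G]=O(1/k)$.
\end{lem}

\begin{proof}
Put $B=2k^2$ and $A=\{\tau\in(0,\infty)^k:\sum_l\tau_l\le B\}$. Each $\tau_l$ is at most its own clock, and each rate in $Q$ is at least $\delta$. A sum of $k$ independent exponential variables of rate $\delta=1/k$ has mean $k^2$ and variance $k^3$. Chebyshev's inequality therefore gives
\begin{equation}\label{eq:outside}
\EE[P(A^c);\mathcal G]\le1/k,\qquad Q(A^c)\le1/k.
\end{equation}

Now work on $\mathcal G$ and let $\tau\in A$. Since $k^6\le\lambda$, we have $B\le\lambda$. The mean value theorem gives
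\[
\frac{r\tau_l}{\lambda}\le\Delta_l\le\frac{r\tau_l}{\lambda}\,e^{B/\lambda}.
\]
Also $a_l\le2k$, and hence $r^2|h_l|^2\le2k\lambda$ by Lemma \ref{lem:rates}. It follows that
\begin{gather*}
\sum_l\Delta_l\langle z,h_l\rangle=\sum_la_l\tau_l+O\Big(\frac{kB^2}{\lambda}\Big),\\
\Big|\sum_l\Delta_lh_l\Big|^2\le\Big(\frac{eB}{\lambda}\Big)^2\,2k\lambda=O\Big(\frac{kB^2}\lambda\Big),\qquad
\frac1\lambda\sum_l|J_l|\tau_l\le\frac{kB}{\lambda}.
\end{gather*}
Here $kB^2/\lambda=4k^5/\lambda\le4/k$. By Proposition \ref{prop:density}, the ratio of the densities of $P$ and $Q$ on $A$ is a constant times $e^{O(1/k)}$. Thus $P(\cdot\,|A)$ and $Q(\cdot\,|A)$ are at total variation distance $O(1/k)$. Together with \eqref{eq:outside}, this proves the lemma.
\end{proof}

Put $\theta=1+2\delta$. On $\mathcal G$ the rates of $Q$ satisfy $0<a_l+\delta\le\theta l$. By Lemma \ref{lem:exp}(a) in Appendix II, $Q$ is the conditional law given $\mathcal H$ of
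\[
\Big(\frac{E_l}{\theta l}+Y_l\Big)_{l\le k},
\]
where the $Y_l$ are nonnegative, and the $E_l$ are i.i.d.\ standard exponential variables independent of $\mathcal H$ and of $(Y_l)$. Define
\[
W=r\exp\Big\{\frac1\lambda\Big(\sum_{l\le k}Y_l+\frac{\log k}{\theta}\Big)\Big\}\quad\text{on }\mathcal G,\qquad W=0\quad\text{on }\mathcal G^c.
\]
By \eqref{eq:decomp}, \eqref{eq:bad} and Lemma \ref{lem:tv},
\[
\dtv\big(M^+,\,We^{G_k/\lambda}\big)=O(1/k),\qquad\text{where}\quad G_k=\frac1\theta\Big(\sum_{l\le k}\frac{E_l}{l}-\log k\Big).
\]
The variable $G_k$ is independent of $W$, and $\dtv(G_k,G)=O(1/k)$ by Lemma \ref{lem:exp}(b),(c). This proves \eqref{eq:main} when $\Sigma$ is invertible.

\subsection{Singular and random covariance}

Fix $n$, and let $\varepsilon$ be the right side of \eqref{eq:main}. Let $\mathcal K$ be the set of laws of $We^{G/\lambda}$, where $W$ takes values in $[0,\infty]$ and is independent of $G$. This is a convex, weakly compact set of probability measures on $[0,\infty]$.

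Let $\mathcal K_\varepsilon$ be the set of probability measures within total variation distance $\varepsilon$ of some element of $\mathcal K$. It is convex. It is also weakly compact, because total variation distance is jointly lower semicontinuous.

We have shown that $\mathcal K_\varepsilon$ contains the law of $M^+$ for every invertible covariance. Replacing $\Sigma$ by $\Sigma+sI$ and letting $s\downarrow0$ extends this to singular covariances. A compact convex set contains the barycenter of every probability measure on it, so mixtures are covered as well. Finally, $M^+$ is finite, so redefining $W$ to be $0$ on $\{W=\infty\}$ does not increase the distance. \qed

\section{From the Gumbel factor to freezing}\label{sec:freezing}

We continue to write $\lambda=2\log n$.

\subsection*{Proof of Corollary \ref{cor:additive}}

Let $W_n$ be given by Theorem \ref{thm:main}. Since $M_n/b_n\to1$ in probability, we have $\PP\{M_n=M_n^+\}\to1$, and $W_n/b_n\to1$ in probability. Put $S_n=\lambda(W_n/b_n-1)$. Then
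\[
\frac\lambda{b_n}\big(W_ne^{G/\lambda}-b_n\big)=S_n+\frac{W_n}{b_n}\,\lambda\big(e^{G/\lambda}-1\big).
\]
As $c\to1$ and $\lambda\to\infty$, the density of $c\lambda(e^{G/\lambda}-1)$ converges pointwise to that of $G$, and hence in $L^1$. Conditioning on $W_n$ gives the first claim.

If $Y_n$ converges in distribution, then $M_n/b_n\to1$ in probability, so $S_n+G$ has the same limit as $Y_n$. Hence $(S_n)$ is tight. The limit is then the law of $S+G$, for any subsequential limit $S$ of $S_n$. \qed

\subsection*{Proof of Corollary \ref{cor:variance}}

The density of $G$ is at most $1/e$. Conditioning on $W$ in \eqref{eq:main} gives the first bound.

Suppose that the second bound fails. Then along some sequence $\EE M_n>0$, and the variance of $Y_n=\lambda(M_n-\EE M_n)/\EE M_n$ converges to some $v<\pi^2/6$. By Corollary \ref{cor:additive}, a subsequence of $Y_n$ converges in distribution to $S+G$ with $S$ independent of $G$. Fatou's lemma gives
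\[
v\ge\EE(S+G)^2\ge\Var G=\pi^2/6,
\]
a contradiction.

For independent coordinates, \eqref{eq:iid} holds together with convergence of second moments. This shows that $\pi^2/6$ is optimal and, on letting $a\downarrow0$, that $1/e$ is optimal. \qed

\subsection*{Proof of Corollary \ref{cor:freezing}}

We drop the superscript $n$. Put $\beta_n=\sqrt\lambda/\sigma_n$. Then $\beta_n\to\beta_c$, $\beta_nm_n=\lambda$, and $\beta_n^2\sigma_n^2=\lambda$.

(a) Let $u_i$ be i.i.d.\ copies of $G/\beta$, independent of $X$, and put $M_n^*=\max_i(X_i+u_i)$. Then
\[
\PP\{M_n^*\le b_n+y\}=\EE\exp\Big\{-e^{-\beta y}\sum_ie^{\beta(X_i-b_n)}\Big\}.
\]
Thus $M_n^*-b_n$ converges in distribution to a real variable $Y$ with distribution function $\EE\exp\{-e^{-\beta y}\mathcal Z\}$.

We claim that the index attaining $M_n^*$ has $u_i=o(m_n)$ in probability. Fix $\varepsilon>0$ and put $\varepsilon'=\varepsilon(\beta-\beta_c)/(2\beta_c)$. We have
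\[
\PP\{\min_iu_i<-\varepsilon m_n\}\le n\exp\{-e^{\beta\varepsilon m_n}\}\longrightarrow0.
\]
Evaluating at the maximizer of $X$ shows that $M_n^*>(1-\varepsilon')m_n$ with probability tending to $1$. The density of $u_i$ is at most $\beta e^{-\beta u}$, so the exponential Chebyshev inequality with parameter $\beta_n$ gives
\begin{align*}
\sum_i\PP\{u_i>\varepsilon m_n,\ X_i+u_i>(1-\varepsilon')m_n\}
&\le n\,e^{\lambda/2-(1-\varepsilon')\lambda}\,\EE[e^{\beta_nu_1};u_1>\varepsilon m_n]\\
&\le\frac{\beta}{\beta-\beta_n}\,e^{\varepsilon'\lambda-(\beta-\beta_n)\varepsilon m_n}.
\end{align*}
This tends to $0$ by the choice of $\varepsilon'$, and the claim follows.

Choose $\varepsilon_n\to0$ so that, with probability tending to $1$, the maximum $M_n^*$ is attained in the set $I=\{i:|u_i|\le\varepsilon_nm_n\}$. Then $M_n^*/m_n\to1$ in probability, and so $b_n\sim m_n$. Define
\[
X_i'=\frac{b_n}{b_n-u_i}X_i\quad(i\in I),\qquad X_i'=0\quad(i\notin I).
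\]
Given $(u_i)$, the vector $X'$ is centered Gaussian. For $i\in I$,
\[
X'_i-b_n=\frac{b_n}{b_n-u_i}\,(X_i+u_i-b_n),
\]
and the prefactor tends to $1$ uniformly in $i$. Hence $\max_iX_i'-b_n\to Y$ in distribution. Since $\lambda/b_n\to\beta_c$, Corollary \ref{cor:additive} shows that $Y\overset d=S+G/\beta_c$ with $S$ independent of $G$. Taking $\mathcal S_{\beta_c/\beta}$ independent of $S$, we get for every $y$
\[
\EE\exp\{-e^{-\beta y}\mathcal Z\}=\EE\exp\{-e^{-\beta_c(y-S)}\}=\EE\exp\{-e^{-\beta y}e^{\beta S}\mathcal S_{\beta_c/\beta}\}.
\]
This proves (a), with $V=e^{\beta S}$.

(b) We use two results of Subag and Zeitouni \cite[Lemma 15 and Theorem 9(a) of the first arXiv version]{SZ}. Suppose that an almost surely nonzero point process $\xi$ satisfies (US)$_c$ with the function $g$. Then:
\begin{enumerate}
\item[(i)] the distribution function of $\mathcal M(\xi)$ is a translate of $g$;
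\item[(ii)] if $g$ is the distribution function of a randomly shifted Gumbel law of rate $c$, then $\xi$ satisfies (SDP)$_c$.
\end{enumerate}
In our setting, $M_n-b_n\to\mathcal M(\xi)$ in distribution. By Corollary \ref{cor:intro}, the law of $\mathcal M(\xi)$ is a randomly shifted Gumbel law of rate $\beta_c$. By (i), $g$ is the distribution function of such a law, and (ii) completes the proof. \qed

\subsection*{The scope of the results}

We close with three examples. The first shows that many shifts occur.

\begin{example}
Let $Z,Z_1,\ldots,Z_p$ be i.i.d.\ standard Gaussian variables, and let $s_j,t_j$, $j\le q$, be fixed real numbers. Put
\[
X_{ij}=\Big(1+\frac{t_j}{2\log p}\Big)Z_i+\frac{s_jZ}{\sqrt{2\log p}}.
\]
As $p\to\infty$ this sequence is extremal. By \eqref{eq:iid}, its rescaled maximum converges to $G+\max_j(s_jZ+t_j)$. By approximation, every convex function of an independent Gaussian variable occurs as a shift. Not every shift occurs, since by Ehrhard's inequality \cite{Ehrhard} the limit must itself be distributed as a convex function of a Gaussian variable.
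\end{example}

The second shows that the Gumbel factor is more general than freezing.

\begin{example}\label{ex:product}
Let $X_{ij}=Y_i+Y'_j$ for $i,j\le p$, where the $Y_i$ and $Y'_j$ are independent centered Gaussian variables of variance $\log p$. The sequence is extremal with $\beta_c=\sqrt2$. Near-maxima that share one index have correlation $1/2$. The centered maximum converges to a sum of two independent Gumbel variables, which is also the law predicted in \cite{FB} for the circular log-correlated model.

For $\beta>\beta_c$, the normalized partition function converges to a product of two independent copies of $\mathcal S_{\beta_c/\beta}$, by \cite{BKL}. Since $\Var\log\mathcal S_\alpha=\frac{\pi^2}6(\alpha^{-2}-1)$, the limit of \eqref{eq:DS} is the distribution function of a law with variance $\frac{\pi^2}{6}(2\beta_c^{-2}-\beta^{-2})$. This depends on $\beta$, so the shape does not freeze.
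\end{example}

The third shows that the number of coordinates cannot be ignored. When $\log n$ is much larger than $(\EE M)^2/\sigma_n^2$, the limit may have no Gumbel factor at all.

\begin{example}
Let $Y_i,Y_j'$, $i,j\le p$, be i.i.d.\ standard Gaussian variables, and let $c_p$ be as in \eqref{eq:iid}. Let $\zeta$ be an independent standard Gaussian vector in $\RR^D$, with $D/c_p^4\to\infty$. Consider the field
\[
Y_i\cos\phi+Y_j'\sin\phi+c_p\big(\sqrt2-\cos\phi-\sin\phi\big)\frac{e\cdot\zeta}{\sqrt D},
\]
indexed by $i$, $j$, $\phi\in[0,\pi/2]$ and Euclidean unit vectors $e\in\RR^D$. The index set may be replaced by a sufficiently fine finite net. All variances tend to $1$, and the maximum $M$ satisfies
\[
c_p(M-\sqrt2c_p)\overset d\longrightarrow Y=\max_{\phi\in[0,\pi/2]}(G\cos\phi+G'\sin\phi),
\]
where $G'$ is an independent copy of $G$. We have $\PP\{Y\le y\}=\exp\{-2e^{-y}\}$ for $y\le0$, while $\PP\{Y\le y\}<\exp\{-2e^{-y}\}$ for $y>0$. So the distribution function of $Y$ is not real analytic. The distribution function of any randomly shifted Gumbel law is real analytic, because it is a Laplace transform evaluated at $e^{-cy}$.
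\end{example}

\section{Appendix I: exact identities}

Call a function on $[0,1)$ \emph{positive} if it is the sum of a power series in $s$ with nonnegative coefficients. Sums, products, exponentials and integrals from $0$ of positive functions are positive. A positive function that tends to $1$ as $s\uparrow1$ equals $\EE s^N$ for some random integer $N\ge0$.

\subsection*{Proof of Theorem \ref{thm:exact}(a)}

For $J\subset U$, let $\eta^J$ be the free field pinned to $0$ on $J\cup\{\partial\}$. For $v\in U\setminus J$, put $\gamma_J(v)=\Var\eta_v^J$, and let $w_J(v)$ be the probability that the random walk from $v$ hits $\partial$ before $J$.

Conditionally on $\eta=x$ on $J$, the field has the law of $\eta^J+x(1-w_J)$. The conditional probability that $\eta\le x$ on $U$ is therefore
\[
p_J(x)=\PP\{\eta^J_v\le xw_J(v)\text{ for all }v\in U\setminus J\}.
\]
Differentiating each constraint in turn, we get
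\[
p_J'(x)=\sum_{v\in U\setminus J}\frac{w_J(v)}{\sqrt{2\pi\gamma_J(v)}}\exp\Big\{-\frac{x^2w_J(v)^2}{2\gamma_J(v)}\Big\}\,p_{J\cup\{v\}}(x).
\]

Let $\pi_v$ be the total conductance at $v$. Decomposing the walk at its last visit to $v$ shows that $w_J(v)/\gamma_J(v)$ equals $\pi_v$ times the probability that the walk from $v$ reaches $\partial$ before visiting $J$ or returning to $v$. This quantity is largest for $J=\emptyset$, where it equals $1/\Var\eta_v$. Since $w_J(v)\le1$, we obtain $w_J(v)^2/\gamma_J(v)\le\sigma^{-2}$.

For $x\ge0$, change variables to $s=\PP\{\sigma|Z_1|\le x\}$. Then $ds/dx$ is a constant times $e^{-x^2/(2\sigma^2)}$, so
\[
\frac{dp_J}{ds}=\sum_{v\in U\setminus J}C_{J,v}\,e^{b_{J,v}x^2}p_{J\cup\{v\}},\qquad C_{J,v},\,b_{J,v}\ge0.
\]
The function $x=\sqrt2\,\sigma\operatorname{erf}^{-1}(s)$ is positive, since the inverse error function has nonnegative Taylor coefficients. Also $p_U=1$. By downward induction on $|J|$, every $p_J$ is a positive function of $s$. Hence $p_\emptyset=\EE s^N$ for some $N$, which is the claim. \qed

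\subsection*{Proof of Theorem \ref{thm:exact}(b)}

Put $s=1-e^{-t}$. We show by induction on $n$ that $\PP\{T\le t\}$ is a positive function of $s$, now allowing sets of measure zero. For $n=0$ the function equals $1$.

Let $U_t$ be the set of indices $i$ such that $A_i$ contains no point at time $t$. A new point $\omega$ completes the covering exactly when $U_t$ is nonempty and $\omega\in A_j$ for all $j\in U_t$. We split according to $i=\min U_t$, and use the independence of the process inside and outside $A_i$. This gives
\[
\frac d{dt}\PP\{T\le t\}=\sum_{i=1}^ne^{-t\mu(A_i)}\int_{A_i}\PP\{T_{i,\omega}\le t\}\,\mu(d\omega),
\]
where $T_{i,\omega}$ is the covering time of the family
\[
\{A_j\setminus A_i:\ j<i\text{ or }\omega\notin A_j\}.
\]
This family has fewer than $n$ sets, each of measure at most $1$. By induction, $\PP\{T_{i,\omega}\le t\}$ is a positive function of $s$.

Since $ds=e^{-t}dt$, passing to the derivative in $s$ replaces $e^{-t\mu(A_i)}$ by $(1-s)^{-(1-\mu(A_i))}$, which is positive. This completes the induction. When all $\mu(A_i)>0$ we have $0<T<\infty$ almost surely, so $\PP\{T\le t\}=\EE(1-e^{-t})^N$ for some $N\ge1$. \qed

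\section{Appendix II: exponential variables}

\begin{lem}\label{lem:exp}
Let $E,E_1,E_2,\ldots$ be i.i.d.\ standard exponential variables.
\begin{enumerate}
\item[(a)] If $0<a\le b$, then $E/a\overset d=E_1/b+Y$, where $Y$ is independent of $E_1$, equals $0$ with probability $a/b$, and is exponential of rate $a$ otherwise.
\item[(b)] For $k\ge2$, we have $\dtv\big(\sum_{l\le k}E_l/l-\log k,\,G\big)\le1/(k-1)$.
\item[(c)] For $\theta\in[1,2]$, we have $\dtv(G/\theta,G)\le C(\theta-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the following identity between Laplace transforms:
\[
\frac a{a+s}=\frac b{b+s}\Big(\frac ab+\Big(1-\frac ab\Big)\frac a{a+s}\Big).
\]

For (b), R\'enyi's representation gives $\sum_{l\le k}E_l/l\overset d=\max_{l\le k}E_l$. Apply the map $y\mapsto e^{-y}$ to both variables in the statement. The first then has density $(1-s/k)^{k-1}$ on $[0,k]$, which is at most $e^{-s}e^{s/k}$. The second has density $e^{-s}$ on $[0,\infty)$. The distance is therefore at most
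\[
\int_0^\infty e^{-s}(e^{s/k}-1)\,ds=\frac1{k-1}.
\]

For (c), the density of $G/\theta$ is $\theta\exp\{-\theta y-e^{-\theta y}\}$. Its derivative in $\theta$ is bounded in $L^1(dy)$, uniformly for $\theta\in[1,2]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aidekon} E. A\"id\'ekon, \emph{Convergence in law of the minimum of a branching random walk}, Ann. Probab. \textbf{41} (2013).

\bibitem{Berman} S. M. Berman, \emph{Limit theorems for the maximum term in stationary sequences}, Ann. Math. Statist. \textbf{35} (1964).

\bibitem{BL} M. Biskup and O. Louidor, \emph{Extreme local extrema of two-dimensional discrete Gaussian free field}, Comm. Math. Phys. \textbf{345} (2016).

\bibitem{BKL} A. Bovier, I. Kurkova and M. L\"owe, \emph{Fluctuations of the free energy in the REM and the $p$-spin SK models}, Ann. Probab. \textbf{30} (2002).

\bibitem{Bramson} M. Bramson, \emph{Convergence of solutions of the Kolmogorov equation to travelling waves}, Mem. Amer. Math. Soc. \textbf{44} (1983).

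\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, \emph{Convergence in law of the maximum of the two-dimensional discrete Gaussian free field}, Comm. Pure Appl. Math. \textbf{69} (2016).

\bibitem{CLD} D. Carpentier and P. Le Doussal, \emph{Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models}, Phys. Rev. E \textbf{63} (2001).

\bibitem{Chatterjee} S. Chatterjee, \emph{Superconcentration and related topics}, Springer, 2014.

\bibitem{CCK} V. Chernozhukov, D. Chetverikov and K. Kato, \emph{Comparison and anti-concentration bounds for maxima of Gaussian random vectors}, Probab. Theory Related Fields \textbf{162} (2015).

\bibitem{CLS} A. Cortines, O. Louidor and S. Saglietti, \emph{A scaling limit for the cover time of the binary tree}, Adv. Math. \textbf{391} (2021).

\bibitem{DRoZ} A. Dembo, J. Rosen and O. Zeitouni, \emph{Limit law for the cover time of a random walk on a binary tree}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{57} (2021).

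\bibitem{DS} B. Derrida and H. Spohn, \emph{Polymers on disordered trees, spin glasses, and traveling waves}, J. Statist. Phys. \textbf{51} (1988).

\bibitem{DEZ} J. Ding, R. Eldan and A. Zhai, \emph{On multiple peaks and moderate deviations for the supremum of Gaussian field}, Ann. Probab. \textbf{43} (2015).

\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni, \emph{Convergence of the centered maximum of log-correlated Gaussian fields}, Ann. Probab. \textbf{45} (2017).

\bibitem{Ehrhard} A. Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. \textbf{53} (1983).

\bibitem{FB} Y. V. Fyodorov and J.-P. Bouchaud, \emph{Freezing and extreme-value statistics in a random energy model with logarithmically correlated potential}, J. Phys. A \textbf{41} (2008).

\bibitem{Giessing} A. Giessing, \emph{Anti-concentration of suprema of Gaussian processes and Gaussian order statistics}, preprint, 2023.

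\bibitem{KOS} A. R. Klivans, R. O'Donnell and R. A. Servedio, \emph{Learning geometric concepts via Gaussian surface area}, Proc. 49th IEEE Symposium on Foundations of Computer Science, 2008.

\bibitem{LS} S. P. Lalley and T. Sellke, \emph{A conditional limit theorem for the frontier of a branching Brownian motion}, Ann. Probab. \textbf{15} (1987).

\bibitem{LM} J. Li and S. Muirhead, \emph{The maximum of a strongly correlated Gaussian process}, arXiv:2605.20700.

\bibitem{LTTT} R. Lockhart, J. Taylor, R. J. Tibshirani and R. Tibshirani, \emph{A significance test for the lasso}, Ann. Statist. \textbf{42} (2014).

\bibitem{Madaule} T. Madaule, \emph{Maximum of a log-correlated Gaussian field}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{51} (2015).

\bibitem{MY} Y. Mittal and D. Ylvisaker, \emph{Limit distributions for the maxima of stationary Gaussian processes}, Stochastic Process. Appl. \textbf{3} (1975).

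\bibitem{Pickands} J. Pickands III, \emph{Maxima of stationary Gaussian processes}, Z. Wahrsch. Verw. Gebiete \textbf{7} (1967).

\bibitem{Renyi} A. R\'enyi, \emph{On the theory of order statistics}, Acta Math. Acad. Sci. Hungar. \textbf{4} (1953).

\bibitem{SchZ} F. Schweiger and O. Zeitouni, \emph{The maximum of log-correlated Gaussian fields in random environment}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{SZ} E. Subag and O. Zeitouni, \emph{Freezing and decorated Poisson point processes}, Comm. Math. Phys. \textbf{337} (2015); arXiv:1404.7346.

\bibitem{Ylvisaker} D. Ylvisaker, \emph{A note on the absence of tangencies in Gaussian sample paths}, Ann. Math. Statist. \textbf{39} (1968).

\end{thebibliography}

\end{document}
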